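# Explicit lossless dimension expanders over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large $d$ and every $n$, we construct in polynomial time $d$ integer $n\times n$ matrices with the following property. Over every field, they expand each subspace of dimension at most $(1-\varepsilon)n/d$ by a factor of at least $(1-\varepsilon)d$, where $\varepsilon=d^{-\Omega(1)}$. Explicit lossless dimension expanders were previously known only over finite fields of size $\Omega(n)$. Our construction starts from the evaluation of skew polynomials over a rational function field.

## 1. Introduction

Linear maps $\Gamma_1,\dots,\Gamma_d:F^n\to F^n$ form a *dimension expander* of degree $d$ if $\sum_j\Gamma_jW$ has larger dimension than $W$, by a fixed factor, whenever the subspace $W$ is not too large. Trivially,
$$\dim\sum_j\Gamma_jW\le\min(d\dim W,\;n).$$
The expander is *lossless* if its expansion factor is $(1-\varepsilon)d$, and *degree-proportional* if the factor is $\Omega(d)$. Random maps are lossless; see [GRX], and [JR] for sharp existence results. The problem is to construct such maps deterministically, with $d$ independent of $n$.

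### Previous results

- Lubotzky and Zelmanov [LZ] obtained constant degree and expansion $1+\Omega(1)$ in characteristic zero.
- Bourgain and Yehudayoff [BY] obtained the same over every field, by constructing the monotone expanders sought in [DS, DW]. Jeronimo, Mittal, Roy and Wigderson [JMRW] amplified such constructions to almost-Ramanujan parameters. Those bounds give at best a factor $d^{1-o(1)}$.
- Forbes and Guruswami [FG] obtained expansion $\Omega(\sqrt d)$ algebraically, over fields of size $\mathrm{poly}(n)$.
- Guruswami, Resch and Xing [GRX] obtained expansion $(1-\varepsilon)d$ up to dimension $(1-\varepsilon)n/d$ over finite fields of size $\Omega(n)$. They obtained expansion $\Omega(\delta d)$ over finite fields of size $n^\delta$.

The algebraic constructions rely on the subspace designs of [GK], which need large fields. The small-field designs of [GXY, GRSZ, GGH, CDG] have losses or field-size requirements that grow with the dimension, so they do not give constant degree over a fixed field. To my knowledge, no explicit lossless or even degree-proportional family was known over any fixed finite field, and no explicit lossless family was known over $\mathbb Q$, $\mathbb R$ or $\mathbb C$.

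### The new result

**Theorem 1.** *For every $\gamma\in(0,1)$ there are $\alpha>0$, $d_0$ and a deterministic algorithm with the following property. Given integers $d\ge d_0$, $n\ge1$ and $N\le d^{1-\gamma}n$, it outputs in time $\mathrm{poly}(n,d)$ integer $n\times N$ matrices $\Gamma_1,\dots,\Gamma_d$ such that, for every field $F$ and every subspace $W\subseteq F^N$,*
$$\dim W\le(1-d^{-\alpha})\frac nd\quad\Longrightarrow\quad\dim\sum_{j=1}^d\Gamma_jW\ge(1-d^{-\alpha})\,d\dim W .$$

Take $N=n$ and $\gamma=1/2$. For every degree $d\ge\mathrm{poly}(1/\varepsilon)$, this gives expansion $(1-\varepsilon)d$ up to dimension $(1-\varepsilon)n/d$. The same matrices work over $\mathbb F_2$, over $\mathbb C$ and over every other field.

The permitted imbalance $N/n$ is also nearly optimal. If $N>jn$, then some nonzero vector is killed by $j$ of the maps, so lossless expansion forces $N\le(\varepsilon d+1)n$. We do not optimize $\alpha$ or $d_0$.

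### Method and credits

Gómez-Torrecillas, Lobillo and Navarro [GLN] carry the BCH method over to skew polynomials with coefficients in a rational function field. They control distance by a determinant along an orbit of the automorphism. We make the same change of setting in the linearized-polynomial construction of [GRX]. The resulting evaluation map needs no field extension, and it has a version over $\mathbb Z$ (§3).

As in [GX, GRX], we restrict the coefficients of the polynomials to a subspace design. The evaluation map tolerates a design whose $c$ members have relative dimension only $c^{-\theta}$. We build such a design over every field (§4), using a buffer as in [CRVW] and a heavy/light analysis in the spirit of [Go, CRT].

Together these give lossless expansion into a target space that is somewhat too large (§5). A load-balancing construction removes the excess (§6).

## 2. Preliminaries

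Write $[n]=\{0,\dots,n-1\}$. "Increasing" means strictly increasing. Lists may have repetitions, and expectations over lists are uniform. "Large" means large in terms of the fixed exponents.

### Leading blocks

For a subspace $W\subseteq X_0\oplus\dots\oplus X_{T-1}$, define its *leading spaces*
$$W_a=\{x_a: x\in W,\ x_{a'}=0\text{ for all }a'>a\}.$$
Then $\sum_a\dim W_a=\dim W$.

For $W\subseteq F^n$, let $\operatorname{lead}(W)\subseteq[n]$ be the set of positions of last nonzero coordinates of vectors in $W$. It has $\dim W$ elements. We identify an increasing map $\varphi:[n]\to[m]$ with the $0/1$ matrix $e_v\mapsto e_{\varphi(v)}$. As observed in [DS, DW],
$$\operatorname{lead}(\varphi W)=\varphi(\operatorname{lead}W).$$

### Lossless families

A family of $d$ integer $n\times N$ matrices is *$(s,\varepsilon)$-lossless, of degree $d$, from dimension $N$ to dimension $n$* if
$$\dim\sum_j\Gamma_jW\ge(1-\varepsilon)d\dim W$$
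for every field $F$ and every $W\subseteq F^N$ with $\dim W\le s$.

We may always decrease $N$ or increase $n$. Two further operations are immediate.

- **Composition.** Follow an $(s,\varepsilon_1)$-lossless family of degree $d_1$ by a $(d_1s,\varepsilon_2)$-lossless family of degree $d_2$. The $d_1d_2$ products form an $(s,\varepsilon_1+\varepsilon_2)$-lossless family.
- **Replication.** The $h$ coordinate inclusions $F^n\to(F^n)^h$ form an $(s,0)$-lossless family for every $s$.

### Three quoted theorems

**Theorem A** (Bourgain–Yehudayoff [BY]). *There are absolute constants $D$ and $\tau>0$ such that, for every $n$, one can construct in polynomial time partial increasing maps $f_0,\dots,f_{D-1}$ from $[n]$ to $[n]$ with $|\bigcup_jf_j(S)|\ge(1+\tau)|S|$ whenever $|S|\le n/2$.*

We may assume that $f_0$ is the identity.

Identify $\mathbb P^1(\mathbb R)$ with $\mathbb T=\mathbb R/\mathbb Z$ by $x\mapsto\mathbb R(\cos\pi x,\sin\pi x)$. Then $\mathrm{SL}_2(\mathbb R)$ acts on $\mathbb T$ by orientation-preserving diffeomorphisms.

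**Theorem B** (restricted spectral gap; Boutonnet–Ioana–Salehi Golsefidy [BIS, Corollary C], extending [BY]). *Every neighbourhood of the identity in $\mathrm{SL}_2(\mathbb R)$ contains a finite symmetric list $\mathcal T$ of elements of $\mathrm{SL}_2(\mathbb Q)$ with the following property. There is a finite-dimensional $V\subset L^2(\mathbb T)$ such that*
$$\Big\|\mathbb E_{g\in\mathcal T}\sqrt{g'}\,(f\circ g)\Big\|_2\le\tfrac12\|f\|_2\qquad\text{for all }f\perp V.$$

This is the cited corollary for $G=\mathrm{SL}_2(\mathbb R)$, $H$ the upper triangular subgroup, and $B=G/H$. Each operator $f\mapsto\sqrt{g'}\,(f\circ g)$ is unitary. The list $\mathcal T$ that we use depends only on $\gamma$, and is a fixed finite part of the algorithm.

**Theorem C** (Guruswami–Umans–Vadhan [GUV]). *Fix $\nu>0$. For all $2\le K\le m$ and $\varepsilon\in(0,1)$ there is an explicit map $G:[m]\times[D']\to[m']$, with*
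$$D'=O\big((\log m\,\log K/\varepsilon)^{1+1/\nu}\big),\qquad m'\le D'^2K^{1+\nu},$$
*such that $|G(S\times[D'])|\ge(1-\varepsilon)D'|S|$ whenever $|S|\le K$.*

In particular, $\mathbb E_y|G(S,y)|\ge(1-\varepsilon)|S|$ for these sets $S$.

## 3. Evaluating skew polynomials

Let $\sigma$ be the automorphism $t\mapsto\zeta t$ of $F(t)$. The skew polynomial ring $F(t)[X;\sigma]$ acts on $F(t)$, with $X$ acting as $\sigma$. Up to a factor $f$, applying a skew polynomial to $f$ gives its right evaluation at $f^{-1}\sigma(f)$. The syndromes of [GLN] are evaluations of this kind.

The skew polynomial $\sum_{a,b}u_{ab}X^bt^a$ acts by
$$t^j\longmapsto\sum_a p_a(\zeta^{a+j})\,t^{a+j},\qquad\text{where }p_a(z)=\sum_bu_{ab}z^b .$$
This is a banded matrix with polynomial codewords on its diagonals; compare [Ro].

The value $p_a(\zeta^m)$ is the residue of $p_a$ modulo $z-\zeta^m$. Our rank bound uses only that these moduli are pairwise coprime. We therefore state it for arbitrary coprime moduli, which removes the need for an element $\zeta$ of large order. We also allow vector coefficients.

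Let $U$ be a finite-dimensional $F$-space and let $d\ge k$. Let $\pi_0,\dots,\pi_{d+k-2}\in F[z]$ be pairwise coprime monic polynomials of degree at least $e\ge1$. For
$$P=\sum_{a\in[k]}p_a(z)t^a,\qquad p_a\in U[z],\quad\deg p_a<h,$$
define
$$\operatorname{ev}_j(P)=\sum_{a\in[k]}(p_a\bmod\pi_{a+j})\,t^{a+j}\qquad(j\in[d]).$$
The *leading vector* of $P\ne0$ is the leading coefficient of its last nonzero $p_a$.

**Lemma 2.** *If $P_1,\dots,P_r$ have linearly independent leading vectors, then the vectors $\operatorname{ev}_j(P_i)$ span an $F$-space of dimension at least $r(d-k-h/e)$.*

*Proof.* We count factors of a determinant with multiplicity, as in [GK]. Let $a_i=\deg_tP_i$, and let $q_i(z)$ be the coefficient of $t^{a_i}$ in $P_i$. Choose a linear map $\Lambda:U\to F^r$ sending the leading vectors to the standard basis. Then
$$\Delta(z)=\det\big(\Lambda q_1(z),\dots,\Lambda q_r(z)\big)$$
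is monic of degree $\sum_i\deg q_i\le rh$.

Let $r-\delta_m$ be the dimension of the $F$-span of the residues $q_i\bmod\pi_m$. Invertible column operations over $F$ make $\delta_m$ columns of the matrix divisible by $\pi_m$. Hence $\pi_m^{\delta_m}$ divides $\Delta$. By coprimality, $\sum_m\delta_m\le rh/e$.

Let $Y$ be the span in the statement, with blocks given by the powers of $t$. For $k-1\le m\le d-1$ we have $m-a_i\in[d]$. The vector $\operatorname{ev}_{m-a_i}(P_i)$ has $t$-degree at most $m$, and its coefficient of $t^m$ is $q_i\bmod\pi_m$. So the $m$-th leading space of $Y$ has dimension at least $r-\delta_m$. Summing over $m$ proves the lemma. ∎

We shall use the moduli $\Phi_q=1+z+\dots+z^{q-1}$ for distinct primes $q$. These are pairwise coprime over every field. Indeed, using the same notation for all positive integers, $\Phi_m-z^{m-m'}\Phi_{m'}=\Phi_{m-m'}$ for $m>m'$. So Euclid's algorithm reaches $\Phi_1=1$.

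## 4. A subspace design over every field

**Proposition 3.** *For every $\theta\in(0,1)$ there is $\beta>0$ such that the following holds for all large integers $c$ and all $s\ge1$. One can construct $0/1$ matrices $B_a$ $(a\in[c])$ of size $u\times s$, with $u\le c^\theta s$. Over every field they are injective, and*
$$\dim\sum_aB_aW_a\ge(1-c^{-\beta})\sum_a\dim W_a$$
*for all subspaces $W_a\subseteq F^s$ with $\sum_a\dim W_a\le s$.*

We first prove the analogous statement for sets and increasing maps. Theorem B provides maps that spread small sets well while enlarging the ambient interval very little.

**Lemma 4.** *For every $\delta\in(0,1/2)$ there is an integer $C\ge1$ such that the following holds for all large integers $b$ and all $n\ge1$. One can construct a list of at most $b^C$ increasing maps $f:[n]\to[n']$, where $n\le n'\le b^\delta n$, such that*
$$\sum_{v\in[n]}\Pr_f[f(v)\in Z]^2\le b^{-4}|Z|\qquad\text{for all }Z\subseteq[n']\text{ with }|Z|\le b^{-C}n .$$

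*Proof.* Choose $\kappa\in(0,1/3)$ with $(1+\kappa)^5\le2^{\delta/3}$. Apply Theorem B to a neighbourhood in which all derivatives lie between $(1+\kappa)^{-1}$ and $1+\kappa$. Put $\mathcal P\psi=\mathbb E_{g\in\mathcal T}\,\psi\circ g$.

Since $V$ is finite-dimensional, there is $\eta>0$ with the following property. If $\psi$ is supported on a set of measure at most $\eta$, its projection to $V$ has norm at most $\|\psi\|_2/10$. This follows from Cauchy–Schwarz applied to an orthonormal basis of $V$.

For such a $\psi\ge0$, the pointwise bound $\psi\circ g\le\sqrt{1+\kappa}\sqrt{g'}\,(\psi\circ g)$ gives
$$\|\mathcal P\psi\|_2^2\le(1+\kappa)\big(\tfrac12+\tfrac1{10}\big)^2\|\psi\|_2^2\le\tfrac12\|\psi\|_2^2 .$$
Applying $\mathcal P$ multiplies the measure of the support by at most $2|\mathcal T|$. Therefore
$$\|\mathcal P^j1_E\|_2^2\le2^{-j}|E|\qquad\text{whenever }|E|\le\eta(2|\mathcal T|)^{-j}.\tag{1}$$

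Set $j=\lceil5\log_2b\rceil$, $L=\lceil(1+\kappa)^j\rceil$ and $n'=13Ln$. For large $b$ we have $13L\le b^\delta$. Choose $C$ so that $|\mathcal T|^j\le b^C$ and $b^{1-C}\le\eta(2|\mathcal T|)^{-j}$ for all large $b$.

For each word $g$ of length $j$ in $\mathcal T$, choose a lift $\tilde g:\mathbb R\to\mathbb R$ with $\tilde g(0)\in[1,3]$. Its derivative lies in $[1/L,L]$. Let $f_g(v)$ be an integer within distance $1$ of $3Ln\,\tilde g(v/n)$. These real numbers lie in $[3Ln,12Ln)$, and consecutive ones differ by at least $3$. So $f_g:[n]\to[n']$ is increasing.

Given $Z$, let $E\subseteq\mathbb T$ be the union of the closed arcs of radius $2L/n$ about the points $w/(3Ln)$, for $w\in Z$. Then
$$|E|\le4L|Z|/n\le b^{1-C}.$$
If $f_g(v)\in Z$, then $g$ maps all of $[v/n,(v+1)/n)$ into $E$. Hence $\mathcal P^j1_E\ge\Pr_g[f_g(v)\in Z]$ on this interval. By (1),
$$\sum_v\Pr_g[f_g(v)\in Z]^2\le n\|\mathcal P^j1_E\|_2^2\le4Lb^{-5}|Z|\le b^{-4}|Z|.\qquad∎$$

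Choosing a map from this list costs up to $b^C$ seeds, which is too many. The next lemma reads the choice from a reusable buffer $R$. It absorbs a digit in $[b]$ using only $b^\delta$ fresh seeds.

**Lemma 5.** *Let $\delta$ and $C$ be as in Lemma 4. There is $\beta_0>0$ such that the following holds for large $b$. There is a set $R$ with $|R|\le4b^{2C}$ and, for every $n$, a list of at most $b^\delta$ maps*
$$\Psi:[n]\times R\times[b]\to[n']\times R,\qquad n\le n'\le b^\delta n,$$
*with these properties.*

1. *For fixed $\Psi,r,i$, the first coordinate of $\Psi(v,r,i)$ is increasing in $v$, and the second does not depend on $v$.*
2. *If $S\subseteq[n]\times R\times[b]$ and $|S|\le n$, then $\mathbb E_\Psi|\Psi(S)|\ge(1-3b^{-\beta_0})|S|$.*

*Proof.* **Construction.** Choose a prime $Q\in[b^C,2b^C]$. Repeat the list of Lemma 4 cyclically to obtain maps $f_x$ indexed by $x\in\mathbb F_Q$. This at most doubles the probability of each entry. Put $R=\mathbb F_Q^2$ and $K=\lfloor Q^2/b\rfloor$.

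Set $\nu=1/(8C)$ and $\beta_0=\delta/(4+4/\nu)$. Apply Theorem C to the set $R\times[b]$, with this $K$ and with error $b^{-\beta_0}$. For large $b$ we get $D'\le b^{\delta/2}$ and $K^\nu\le b^{1/4}$, so $D'^2K^{1+\nu}\le Q^2$. We may therefore regard the resulting map as
$$G:R\times[b]\times[D']\to R.$$

Let $\ell=\lceil b^{\beta_0}\rceil\le b^{\delta/2}$. For $l\in[\ell]$, $y\in[D']$ and $r=(r_0,r_1)$, define
$$\Psi_{l,y}(v,r,i)=\big(f_{r_0+lr_1}(v),\;G(r,i,y)\big).$$
There are at most $b^\delta$ such maps, and property 1 is clear.

**Few elements are heavy.** Fix $S$, and put
$$S_{l,w}=\{(v,r,i)\in S:f_{r_0+lr_1}(v)=w\},\qquad Z_l=\{w:|S_{l,w}|>K\}.$$
Call an element of $S$ *$l$-heavy* if it lies in $S_{l,w}$ for some $w\in Z_l$. We have $|Z_l|\le b|S|/Q^2\le b^{-C}n$. By Lemma 4, the function $p_l(v)=\Pr_x[f_x(v)\in Z_l]$ satisfies
$$\sum_vp_l(v)^2\le4b^{-3}|S|/Q^2 .$$

For $l\ne l'$, the map $r\mapsto(r_0+lr_1,\;r_0+l'r_1)$ is a bijection of $\mathbb F_Q^2$. So the number of elements that are both $l$-heavy and $l'$-heavy is at most
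$$bQ^2\sum_vp_l(v)p_{l'}(v)\le4|S|/b^2,$$
by Cauchy–Schwarz.

Every integer $x\ge0$ satisfies $x\le1+\binom x2$. Apply this to the number of indices $l$ for which a given element is heavy. It follows that the average over $l$ of the number of $l$-heavy elements is at most
$$\Big(\frac1\ell+\frac{2\ell}{b^2}\Big)|S|\le2b^{-\beta_0}|S|.$$

**The other elements rarely collide.** Each $f_x$ is injective, so the projection $(v,r,i)\mapsto(r,i)$ is injective on $S_{l,w}$. For $w\notin Z_l$, Theorem C gives
$$\mathbb E_y|\Psi_{l,y}(S_{l,w})|\ge(1-b^{-\beta_0})|S_{l,w}|.$$
The images for distinct $w$ are disjoint. Summing over $w\notin Z_l$ and averaging over $l$ proves property 2. ∎

*Proof of Proposition 3.* Take $\delta=\theta/4$, $J=\lceil2C/\delta\rceil$ and $b=\lceil c^{1/J}\rceil$. Write each $a\in[c]$ as a string of $J$ digits in $[b]$, and fix $r_*\in R$.

Start from the state $(v,r_*)\in[s]\times R$. Read the digits of $a$ one at a time. At each step, apply a map of Lemma 5 to the current state and the current digit.

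Let $\Omega$ be the set of sequences of $J$ choices of maps, so $|\Omega|\le b^{\delta J}$. For $\omega\in\Omega$, the final state defines a map
$$\varphi_{a,\omega}:[s]\to[n_J]\times R,\qquad n_J\le b^{\delta J}s .$$
By property 1, this map is increasing for the lexicographic order.

Let $S_a\subseteq[s]$ satisfy $\sum_a|S_a|\le s$. Track the set of pairs (current state, unread digits) arising from all $a$ and all $v\in S_a$. It always has at most $s$ elements. At each step, condition on the earlier choices and apply property 2 separately for each value of the digits that will remain unread. This gives
$$\mathbb E_\omega\Big|\bigcup_a\varphi_{a,\omega}(S_a)\Big|\ge(1-3Jb^{-\beta_0})\sum_a|S_a|.\tag{2}$$

Define $B_ax=(\varphi_{a,\omega}x)_{\omega\in\Omega}$. This map is injective. For large $c$ we have $b^J\le2c$, so its target has dimension
$$u\le4b^{2\delta J+2C}s\le4(2c)^{3\theta/4}s\le c^\theta s .$$

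Finally, take $S_a=\operatorname{lead}(W_a)$. For each $\omega$, the space $\sum_aB_aW_a$ projects onto $\sum_a\varphi_{a,\omega}W_a$. The leading positions of the latter space include $\bigcup_a\varphi_{a,\omega}(S_a)$. So (2) proves the proposition with $\beta=\beta_0/(2J)$. ∎

## 5. Lossless expansion into a slightly oversized space

**Lemma 6.** *For every $\theta\in(0,1/6)$ there is $\beta>0$ such that the following holds for all large real $c$ and all $s\ge1$. One can construct an $(s,c^{-\beta})$-lossless family of degree $d\le c^{1/3+\theta}$, from dimension $\lfloor cs\rfloor$ to dimension at most $c^{1/3+\theta}ds$.*

*Proof.* Put $k=\lceil c^{1/3}\rceil$ and $d=\lceil k^{1+\theta}\rceil$. Apply Proposition 3 with $k^3$ indices and exponent $\theta/3$. It gives matrices
$$B_{ab}:F^s\to U=F^u\qquad(a\in[k],\ b\in[k^2]),$$
with $u\le k^\theta s$ and error $k^{-3\beta'}$ for some $\beta'>0$.

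Take the moduli $\pi_m=\Phi_{q_m}$, where $q_0<q_1<\dots<q_{d+k-2}$ are the first primes exceeding $k$. Their degrees are at least $k$ and at most $O(d\log d)$. For $x=(x_{ab})\in(F^s)^{k^3}$, define
$$P_x=\sum_{a,b}(B_{ab}x_{ab})\,z^bt^a,\qquad\Gamma_jx=\operatorname{ev}_j(P_x)\quad(j\in[d]).$$
The moduli are monic integer polynomials, so the $\Gamma_j$ are integer matrices independent of $F$. Their common target has dimension at most
$$u\cdot2d\cdot O(d\log d)=O(k^{1+2\theta}\log k)\,ds\le c^{1/3+\theta}ds .$$

Let $\dim W\le s$, and let $W_{ab}$ be the leading spaces of $W$ for the lexicographic order on $(a,b)$. If $x_{ab}$ is the last nonzero block of $x$, then the leading vector of $P_x$ is $B_{ab}x_{ab}$. Thus the leading vectors of the polynomials $P_x$, for $0\ne x\in W$, span $\sum_{a,b}B_{ab}W_{ab}$.

By Proposition 3, this space has dimension $r\ge(1-k^{-3\beta'})\dim W$. Lemma 2, with $h=k^2$ and $e=k$, gives
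$$\dim\sum_j\Gamma_jW\ge r(d-2k)\ge\big(1-k^{-3\beta'}-2k^{-\theta}\big)\,d\dim W .$$
Any positive $\beta<\min(\beta',\theta/3)$ works. ∎

**Proposition 7.** *For every $\theta\in(0,1)$ there is $\beta>0$ such that the following holds for all large real $c$ and all $s\ge1$. One can construct an $(s,c^{-\beta})$-lossless family of degree $d\le c^{1/2+\theta}$, from dimension $\lfloor cs\rfloor$ to dimension at most $c^\theta ds$.*

*Proof.* Choose $\rho\in(1/3,1/2)$ with $\rho/(1-\rho)\le1/2+\theta$, and an integer $I$ with $\rho^I\le\theta$. Use Lemma 6 with its exponent $1/3+\theta$ replaced by $\rho$.

Compose the resulting families for the parameters $c,c^\rho,\dots,c^{\rho^{I-1}}$. At each stage, replace $s$ by $s$ times the degree accumulated so far. The total degree satisfies
$$d\le c^{\rho+\rho^2+\cdots}\le c^{1/2+\theta},$$
and the final dimension is at most $c^{\rho^I}ds$. The total error is a sum of $I$ fixed negative powers of $c$. ∎

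## 6. Filling the target space

**Proposition 8.** *There is an absolute constant $A$ such that the following holds for all integers $k\ge2$ and $s\ge1$. One can construct an $(s,1/k)$-lossless family of degree $d\le k^A$, from dimension $ks$ to dimension at most $(1+1/k)^3ds$.*

We need increasing maps that spread mass almost uniformly over their target.

**Lemma 9.** *For $\lambda\in(0,1/2]$ there are integers $H,M\le\lambda^{-O(1)}$ with the following property. For every $n$, one can construct a list of $M$ increasing maps $\varphi:[n]\to[Hn]$ such that, for every $g:[n]\to\mathbb R$, the function $\mu(w)=\mathbb E_\varphi\sum_{v:\varphi(v)=w}g(v)$ satisfies*
$$\sum_w\mu(w)^2\le\frac{(\sum_vg(v))^2}{Hn}+\frac\lambda H\sum_vg(v)^2 .$$

*Proof.* Take the maps $f_j$ of Theorem A. We first extend them to total increasing maps into a larger ordered set.

For each pair $(j,v)$ with $v\notin\operatorname{dom}f_j$, create a new point to serve as $f_j(v)$. Place it in the gap just after $f_j(v')$, where $v'$ is the largest element of the original domain below $v$. If there is no such $v'$, place it before all of $[n]$. Order the new points within a gap lexicographically by $(v,j)$.

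The classes $C_y=\{(j,v):f_j(v)=y\}$ partition $[D]\times[n]$, and each has at most $D$ elements. Identify $[D]\times[n]$ with $[Dn]$ by listing the classes in the order of $y$.

For $j\in[D]$ and $i\in[D!]$, let $\varphi_{j,i}(v)$ be element number $i\bmod|C_y|$ of $C_y$, where $y=f_j(v)$. These maps $[n]\to[Dn]$ are increasing. Define
$$(\mathcal Ag)(w)=D\,\mathbb E_{j,i}\sum_{v:\varphi_{j,i}(v)=w}g(v).$$
On $C_y$, this function equals the average $m_y$ of $g(v)$ over $(j,v)\in C_y$. So $\mathcal A$ preserves means with respect to the uniform measures, and
$$\operatorname{Var}g-\operatorname{Var}\mathcal Ag=\frac1{Dn}\sum_y\sum_{(j,v)\in C_y}(g(v)-m_y)^2 .$$

The inner sum equals $1/|C_y|$ times the sum of squared differences over unordered pairs in $C_y$. For $y\in[n]$, the class $C_y$ contains $(0,y)$. Hence, summing over the original domains,
$$\operatorname{Var}g-\operatorname{Var}\mathcal Ag\ge\frac1{D^2n}\sum_j\sum_{v\in\operatorname{dom}f_j}\big(g(v)-g(f_j(v))\big)^2\ge\frac{\tau^2}{4D^3}\operatorname{Var}g .$$
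The last step is Cheeger's inequality. The multigraph with edges $\{v,f_j(v)\}$ has maximum degree at most $2D$ and edge expansion at least $\tau$.

Now compose $m=O(\log(1/\lambda))$ independent steps, on $[n],[Dn],\dots$, so that the variance shrinks by a factor $\lambda$. Put $H=D^m$ and $M=(D\cdot D!)^m$. The composite operator sends $g$ to $H\mu$. Therefore
$$\mathbb E(H\mu)^2\le(\mathbb Eg)^2+\lambda\,\mathbb Eg^2,$$
which is the claim. ∎

*Proof of Proposition 8.* Apply Lemma 9 with $\lambda=k^{-3}$ and $n=s$. Begin by replicating $k^2H$ times. It remains to construct a $(k^2Hs,1/k)$-lossless family on $(F^s)^T$, where $T=k^3H$.

**Construction.** Let $Q$ be the least prime at least $\max(T,6k^2M)$. Index the maps of Lemma 9 cyclically by $\mathbb F_Q$. For $\omega\in\mathbb F_Q^2$ and $a\in[T]$, let $\varphi_{a,\omega}$ be the map with index $\omega_0+a\omega_1$. For random $\omega$ these maps are pairwise independent. Each entry of the list has probability at most $(1+M/Q)/M$.

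Put $r=k^2+k$. For $x=(x_a)\in(F^s)^T$, define $E_\omega x\in F[y,z]^{[Hs]\times[r]}$ by
$$(E_\omega x)_{v,i}=\sum_{a\in[T]}y^az^{ai}\,(\varphi_{a,\omega}x_a)_v .$$
Its degree in each variable is less than $Tr$.

Let $h=kTr$. For $\omega\in\mathbb F_Q^2$ and $e,e'\in[h]$, let $\Gamma_{\omega,e,e'}x$ be the vector $y^ez^{e'}E_\omega x$, placed in a direct summand indexed by $\omega$. Reading off coefficients makes these maps integer matrices.

Including the initial replication, the degree is $d=k^2HQ^2h^2=k^{O(1)}$. The target has dimension at most
$$Q^2(h+Tr)^2\cdot Hs\cdot r=(1+1/k)^3ds .$$

**Rank in terms of loads.** Let $W\subseteq(F^s)^T$ have dimension $w\le k^2Hs$. Let $W_a$ be its leading spaces, and put $S_a=\operatorname{lead}(W_a)$. Define the load of a position $v\in[Hs]$ by
$$\ell_\omega(v)=|\{a:v\in\varphi_{a,\omega}(S_a)\}|.$$
The loads sum to $w$. We claim that
$$\operatorname{rank}_{F(y,z)}E_\omega W\ge\sum_v\min(\ell_\omega(v),r).\tag{3}$$

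For each $a$ and each $p\in S_a$, choose $x\in W$ whose last nonzero block is $x_a$, with last nonzero coordinate $p$ in that block. Then $E_\omega x$ has $y$-degree $a$. Its coefficient of $y^a$ vanishes at all positions beyond $v=\varphi_{a,\omega}(p)$. At position $v$, that coefficient is a nonzero multiple of $(1,z^a,\dots,z^{a(r-1)})$.

For each $v$, keep $\min(\ell_\omega(v),r)$ of the chosen vectors that end at $v$ in this sense. They have distinct indices $a$, so their Vandermonde vectors are independent over $F(z)$. By triangularity in $v$, the leading $y$-coefficients of all the kept vectors are independent over $F(z)$. Some maximal minor of the kept vectors $E_\omega x$ therefore has a nonzero leading coefficient in $y$. This proves (3).

If polynomial vectors are independent over $F(y,z)$, then their monomial multiples are independent over $F$. Consequently
$$\dim\sum_{\omega,e,e'}\Gamma_{\omega,e,e'}W\ge Q^2h^2\;\mathbb E_\omega\sum_v\min(\ell_\omega(v),r).\tag{4}$$

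**The loads are balanced.** The average load is $\bar\ell=w/(Hs)\le k^2$. Apply Lemma 9 to $g=\sum_a1_{S_a}$. Since $\sum g=w$ and $0\le g\le T$,
$$\sum_v\mu(v)^2\le\bar\ell w+\lambda Tw/H=(\bar\ell+1)w .$$
Pairwise independence and the bound $(1+M/Q)^2\le1+1/(2k^2)$ give
$$\mathbb E_\omega\sum_v\ell_\omega(v)^2\le w+(1+M/Q)^2\sum_v\mu(v)^2\le(\bar\ell+3)w .$$
Thus $\mathbb E_\omega\sum_v(\ell_\omega(v)-\bar\ell)^2\le3w$.

For every real $\ell$,
$$(\ell-r)_+\le(\ell-\bar\ell-k)_+\le\frac{(\ell-\bar\ell)^2}{4k}.$$
Hence
$$\mathbb E_\omega\sum_v\min(\ell_\omega(v),r)\ge w-\frac{3w}{4k}.$$
Together with (4), this proves the proposition. ∎

## 7. Proof of Theorem 1

Put $\theta=\gamma/(4A+4)$, and let $\beta$ be given by Proposition 7. Fix
$$0<\alpha<\min(\beta,\;\theta,\;\gamma^2/4).$$
Let $d$ be large, and set
$$s=\lfloor(1-d^{-\alpha})n/d\rfloor,\qquad c=4d^{2-\gamma},\qquad k=\lceil c^\theta\rceil .$$
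If $s=0$ there is nothing to prove. Otherwise $s\ge n/(4d)$, so $N\le cs$. Note also that $c\ge d$.

Proposition 7 gives an $(s,c^{-\beta})$-lossless family of degree $d_1\le c^{1/2+\theta}$, from dimension $N$ to dimension $kd_1s$. Follow it by the family of Proposition 8 with parameters $k$ and $d_1s$, which has degree $d_2\le k^A$. The composite has degree
$$d_1d_2\le2^Ac^{1/2+\gamma/4}=O\big(d^{1-\gamma^2/4}\big).$$

Replicate $\lfloor d/(d_1d_2)\rfloor$ times. Then add fewer than $d_1d_2$ zero maps to make the degree exactly $d$. The resulting family is $(s,\varepsilon)$-lossless with
$$\varepsilon\le d^{-\beta}+d^{-\theta}+O\big(d^{-\gamma^2/4}\big)\le d^{-\alpha}.$$
Its target has dimension at most
$$(1+1/k)^3ds\le(1+7d^{-\theta})(1-d^{-\alpha})\,n\le n .$$
Padding with zero rows gives the required matrices.

It remains to check the running time. For fixed $\gamma$, all lists, primes and intermediate dimensions are bounded by a polynomial in $n$ and $d$. The maps in Lemma 4 require evaluating elementary functions to only $O(\log(nd))$ bits of precision. Each final matrix is a product of a bounded number of integer matrices, each computable in polynomial time. No step depends on the field. ∎
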